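# Convolution algebras and the Gabber–Kac theorem for arbitrary generalized Cartan matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Geiß, Leclerc and Schröer realized $U(\mathfrak n)$, in Dynkin type, as a convolution algebra of constructible functions on the modules of an algebra $H(C,D,\Omega)$. Fei recently proved their conjecture that this holds for all symmetrizable $C$. We prove it for every generalized Cartan matrix, symmetrizable or not, for every orientation, and with coefficients in any commutative ring. The proof also removes the symmetrizability hypothesis from the Gabber–Kac theorem and from the Weyl–Kac character formula for irreducible modules.

## 1. Introduction

### 1.1. The algebras

Let $Q$ be a finite quiver without loops on $I=\{1,\dots,n\}$. Multiple arrows and oriented cycles are allowed. Fix positive integers $d_i$. For each arrow $\beta$ and each endpoint $i$ of $\beta$, fix an integer $1\le m(\beta,i)\le d_i$. Add a loop $\varepsilon_i$ at every vertex, and let $H=H(Q,m,d)$ be the quotient of the resulting complex path algebra by
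$$\varepsilon_i^{d_i}=0,\qquad \varepsilon_i^{m(\beta,i)}\beta=\beta\,\varepsilon_j^{m(\beta,j)}\quad(\beta\colon j\to i).$$
The bound $m(\beta,i)\le d_i$ is only a normalization, since replacing $m(\beta,i)$ by $\min(m(\beta,i),d_i)$ does not change $H$. The *Cartan matrix* $C=(c_{ij})$ of these data is
$$c_{ii}=2,\qquad c_{ij}=-\sum_{\beta\text{ joining }i\text{ and }j}m(\beta,j)\quad(i\neq j).$$

Every generalized Cartan matrix $C$ arises in this way. For $c_{ij}<0$ put $g_{ij}=\gcd(|c_{ij}|,|c_{ji}|)$ and $f_{ij}=|c_{ij}|/g_{ij}$. Join $i$ and $j$ by $g_{ij}$ arrows with $m(\beta,j)=f_{ij}$ and $m(\beta,i)=f_{ji}$, and choose any positive integers $d_j$ with $d_j\ge f_{ij}$ for all $i$ adjacent to $j$. If $D=\operatorname{diag}(d_i)$ is a symmetrizer, these inequalities are automatic. For an acyclic orientation $\Omega$ we then get the algebra $H(C,D,\Omega)$ of [GLS].

For a non-symmetrizable example, take the arrows $2\to1$, $3\to2$ and $\gamma\colon3\to1$, and one loop $\varepsilon$ at $1$, with $\varepsilon^2=0=\varepsilon\gamma$. Here $d=(2,1,1)$, $c_{21}=-2$, and all other off-diagonal entries are $-1$.

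All $H$-modules are finite-dimensional. Put $H_i=\mathbb C[\varepsilon_i]/(\varepsilon_i^{d_i})$. A module $M$ is *locally free* if each $M_i$ is free over $H_i$. Let $E_i$ be $H_i$, regarded as an $H$-module supported at $i$.

For a commutative ring $R$, the isomorphism-invariant $R$-valued constructible functions on the module varieties of $H$ form a graded algebra under
$$(f*g)(M)=\int_{N\subseteq M}f(N)\,g(M/N)\,d\chi,$$
where $\chi$ is the compactly supported Euler characteristic. Let $\theta_i^{(r)}$ be the characteristic function of $E_i^r$, and put $\theta_i=\theta_i^{(1)}$. Let $\mathcal M_R(H)$ be the subalgebra generated by all $\theta_i^{(r)}$.

The diagonal torus fixes exactly $r!$ complete flags of free submodules of $H_i^r$, so $\theta_i^r=r!\,\theta_i^{(r)}$. Thus $\mathcal M_{\mathbb C}(H)$ is generated by the $\theta_i$, as in [GLS]. All these functions are supported on locally free modules.

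Let $\mathfrak g=\mathfrak n^-\oplus\mathfrak h\oplus\mathfrak n$ be the Lie algebra defined by the Chevalley–Serre presentation from a realization of $C$, with $\alpha_j(h_i)=c_{ij}$. Then $U=U(\mathfrak n)$ has generators $e_i$ and defining relations
$$(\operatorname{ad}e_i)^{1-c_{ij}}e_j=0\qquad(i\ne j).$$
It is graded by $\nu=\sum\nu_i\alpha_i$, and we put $|\nu|=\sum\nu_i$. Let $U_{\mathbb Z}$ be the subring generated by the elements $e_i^{(r)}=e_i^r/r!$. Let $\sigma\colon U\to U(\mathfrak n^-)$ be the anti-isomorphism with $\sigma(e_i)=f_i$.

For a dominant integral weight $\lambda$, put $\lambda_i=\lambda(h_i)$. Let $V(\lambda)$ be the *maximal* integrable module of highest weight $\lambda$, with highest weight vector $\zeta$. That is, $u\mapsto\sigma(u)\zeta$ induces an isomorphism
$$U\Big/\sum_i e_i^{\lambda_i+1}U\;\xrightarrow{\sim}\;V(\lambda).\tag{1}$$
The contravariant Hermitian form $\langle\,,\rangle$ on $V(\lambda)$ is determined by $\langle\zeta,\zeta\rangle=1$ and the adjointness of $e_i$ and $f_i$. Distinct weight spaces are orthogonal. The quotient by the radical of the form is the irreducible module $L(\lambda)$.

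### 1.2. Previous results

The assignment $e_i\mapsto\theta_i$ was known to give $U\cong\mathcal M_{\mathbb C}(H)$ in the following cases.

- All $d_i=1$, so that $C$ is symmetric. This is due to Schofield [S]; see also [Lu]. Hennecart [He] proved an integral version.
- $C$ is of Dynkin type and $D$ is a symmetrizer [GLS, Theorem 1.1].
- $C$ is of type $\widetilde C_n$ and $D$ is the minimal symmetrizer [CG].
- $C$ is symmetrizable, $D$ is a symmetrizer and $\Omega$ is acyclic. This is Fei's theorem [F, Theorem D], stated with rational coefficients. It proves [GLS, Conjecture 7.2] and is the best previous result.

Fei [F] also constructs an integral basis by means of monodromy traces, and Shi [Sh] studies convolution algebras of generalized preprojective algebras. Both assume that $C$ is symmetrizable.

For symmetrizable $C$, the Gabber–Kac theorem [GK] says that $\mathfrak g$ has no nonzero ideal meeting $\mathfrak h$ trivially, and one has $V(\lambda)=L(\lambda)$. The proofs use the Casimir operator. For non-symmetrizable $C$, the Gabber–Kac statement has been an open problem; see [Mar, Remark 3.19], and arXiv:2604.15943, §2.2.2 for a recent mention. Kumar [Ku1] and Mathieu [Mat] computed the character of $V(\lambda)$ for arbitrary $C$, but not that of $L(\lambda)$.

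### 1.3. New results

**Theorem A.** *Let $H=H(Q,m,d)$ be any of the above algebras, with Cartan matrix $C$.*

1. *The assignment $e_i\mapsto\theta_i$ defines a Hopf algebra isomorphism $\eta\colon U(\mathfrak n)\to\mathcal M_{\mathbb C}(H)$.*
2. *The function $\eta(u)$ is integer-valued if and only if $u\in U_{\mathbb Z}$.*
3. *For every commutative ring $R$, the map $\eta$ induces a Hopf algebra isomorphism $R\otimes U_{\mathbb Z}\to\mathcal M_R(H)$.*

The coproduct on functions is $(\Delta f)(X,Y)=f(X\oplus Y)$. Compared with Fei's theorem, $C$ need not be symmetrizable, $D$ need not be a symmetrizer, the orientation need not be acyclic, and the coefficients are arbitrary.

The next theorem shows in particular that $\mathfrak n$ is also the positive part of the Kac–Moody algebra in the sense of [K].

**Theorem B.** *Let $C$ be any generalized Cartan matrix.*

1. *For every dominant integral $\lambda$, the contravariant Hermitian form on $V(\lambda)$ is positive definite. In particular $V(\lambda)=L(\lambda)$.*
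2. *The Lie algebra $\mathfrak g$ has no nonzero ideal meeting $\mathfrak h$ trivially.*
3. *The Weyl–Kac character formula holds for $L(\lambda)$, for every dominant integral $\lambda$.*

### 1.4. Method and credit

We unfold $C$ to a simply laced forest $T$, usually infinite. We show that the dimension sequences of certain graded preprojective modules on $T$ satisfy the Demazure recursion *for $C$*. This gives enough functionals to prove that unfolding loses no information. Finally, we turn representations of $T$ into locally free $H$-modules without changing Euler characteristics of flags.

Several ingredients have antecedents. Auxiliary quivers and torus actions are used in the symmetrizable case in [F, Appendix A] and [Sh]. Iterated torus actions for tree modules are due to Haupt [Ha]. Infinite unfoldings appear in cluster theory in [HL]. Section 5 adapts Nakajima's graded quiver varieties and monomial crystals [N] (compare the product monomial crystals of [KTWWY]) and Kashiwara's string argument [Ka]. The functionals in Section 6 are Lusztig's [Lu], and their triangularity is the usual one for string parametrizations.

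## 2. Quoted results

**(Q1) Euler characteristics.** For a $\mathbb C^*$-action on a complex variety $Z$, one has $\chi(Z)=\chi(Z^{\mathbb C^*})$. Consequently $\Delta$ is multiplicative for convolution. This is [GLS, Proposition 4.5], whose proof applies to any finitely generated algebra. Characteristic functions of indecomposable modules are primitive. Hence their iterated commutators are primitive, and so vanish on decomposable modules.

**(Q2) Symmetric Kac–Moody algebras** [K, Theorem 9.11, Corollary 10.4, Theorem 11.7]. If $C$ is symmetric, the contravariant Hermitian form on $V(\lambda)$ is positive definite.

**(Q3) The Kumar–Mathieu theorem** ([Ku1], [Mat]; see [Ku2, Theorems 8.2.9 and 8.3.1]). Let $C$ be any generalized Cartan matrix. Define the Demazure operators by
$$\partial_i(\mathrm e^\mu)=\frac{\mathrm e^\mu-\mathrm e^{s_i\mu-\alpha_i}}{1-\mathrm e^{-\alpha_i}},\qquad\text{so that }\partial_i^2=\partial_i.$$
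For a reduced expression $w=s_{j_k}\cdots s_{j_1}$, the Demazure module $V_w=U\cdot V(\lambda)_{w\lambda}$ has character $\partial_{j_k}\cdots\partial_{j_1}\mathrm e^\lambda$. Moreover, the character of $V(\lambda)$ is given by the Weyl–Kac formula.

By $\mathfrak{sl}_2$-theory and PBW, $\mathbb C[f_i]V_w$ equals $V_{s_iw}$ if $s_iw>w$, and equals $V_w$ otherwise. In the second case $\partial_i$ fixes $\operatorname{ch}V_w$. So for *every* word, reduced or not,
$$\operatorname{ch}\big(\mathbb C[f_{j_k}]\cdots\mathbb C[f_{j_1}]\zeta\big)=\partial_{j_k}\cdots\partial_{j_1}\mathrm e^\lambda.\tag{2}$$

**(Q4) Ordinary quivers.** Suppose that $Q$ is acyclic and all $d_i=1$. Then $\eta$ is injective ([S]; see [Lu, §10] and [He]). By [He, Theorems 1.2 and 1.4], the characteristic cycle map sends $\eta(U_{\mathbb Z})$ isomorphically onto the $\mathbb Z$-span of the irreducible components of Lusztig's nilpotent varieties. Integer-valued constructible functions have integral characteristic cycles. Hence, in this case, $\eta(u)$ is integer-valued only if $u\in U_{\mathbb Z}$.

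The integral part of (Q4) is used only for parts (2) and (3) of Theorem A.

## 3. The Serre relations

**Lemma 3.1.** *For $i\ne j$ we have $(\operatorname{ad}\theta_i)^{1-c_{ij}}\theta_j=0$.*

*Proof.* Put
$$p=\sum_{\beta\colon j\to i}m(\beta,j),\qquad q=\sum_{\beta\colon i\to j}m(\beta,j),$$
so that $p+q=-c_{ij}$. By (Q1), it suffices to show that every module $M$ in the support of $\theta_i^r*\theta_j*\theta_i^s$, with $r+s=p+q+1$, is decomposable.

Such an $M$ is locally free with $M_j\cong H_j$. It has a submodule $A\cong E_i^r$ such that $A\oplus M_j$ is also a submodule. Thus the arrows $j\to i$ have image in $A$, and the arrows $i\to j$ kill $A$. Write $M_i=A\oplus B$ as $H_i$-modules. Either $r>p$ or $s>q$.

Suppose $r>p$, and let $z$ generate $M_j$. By the relations of $H$, the $H_i$-module generated by the images of the arrows $\beta\colon j\to i$ is generated by the $p$ elements $\beta\varepsilon_j^tz$ with $0\le t<m(\beta,j)$. By Smith normal form, it lies in a free summand $A'$ of $A$ of rank $p$. Write $A=A'\oplus A''$. Then
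$$M=A''\oplus(A'\oplus B\oplus M_j)$$
is a nontrivial decomposition of $H$-modules.

If $s>q$, apply this argument to the dual module $M^*$ over $H(Q^{\mathrm{op}},m,d)$. Duality exchanges $r$ with $s$ and $p$ with $q$. ∎

We therefore have a surjective algebra homomorphism $\eta\colon U\to\mathcal M_{\mathbb C}(H)$. By (Q1), it respects coproducts.

## 4. Unfolding to a forest

A *port of type $i$* is a pair $(\beta,p)$, where $\beta$ is an arrow of $Q$ incident with $i$ and $0\le p<m(\beta,i)$.

We construct a quiver $T$ whose vertices $v$ have types $\tau(v)\in I$. Start with isolated *base vertices* $o_1,\dots,o_n$, with $\tau(o_i)=i$. At each stage, do the following for every existing vertex $v$ and every port $(\beta,p)$ of type $\tau(v)$ not yet used at $v$. Add a new vertex whose type is the other endpoint of $\beta$. Join it to $v$ by an arrow lying over $\beta$, with the orientation of $\beta$. This arrow uses the port $(\beta,p)$ at $v$ and the port $(\beta,0)$ at the new vertex.

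The union $T$ of all stages is a locally finite forest. At each vertex, every port of its type is used exactly once. Write $p(b,v)$ for the number of the port used by the arrow $b$ at $v$. Write $v\sim w$ for adjacency, and put $T_i=\tau^{-1}(i)$. By the definition of $C$:

**(T)** *A vertex of $T_j$ has exactly $-c_{ij}$ neighbours in $T_i$ for $i\neq j$, and none in $T_j$.*

Let $F$ be a finite set of vertices of $T$, regarded as a full subquiver, and put $F_i=F\cap T_i$. Its graph defines a symmetric Kac–Moody algebra $\mathfrak g_F$ with generators $e_v,f_v,h_v$. Let $U_F$ and $U_{F,\mathbb Z}$ be the analogues of $U$ and $U_{\mathbb Z}$. Put
$$\mathbf e_i=\sum_{v\in F_i}e_v,\qquad \mathbf f_i=\sum_{v\in F_i}f_v,\qquad \mathbf h_i=\sum_{v\in F_i}h_v .$$

**Lemma 4.1.** *There is a homomorphism $\iota_F\colon U\to U_F$ with $e_i\mapsto\mathbf e_i$. It maps $U_{\mathbb Z}$ into $U_{F,\mathbb Z}$.*

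*Proof.* The elements $e_v$ with $v\in F_i$ commute. Let $w\in F_j$ with $j\ne i$, and let $v_1,\dots,v_r\in F_i$. Then $\operatorname{ad}e_{v_1}\cdots\operatorname{ad}e_{v_r}(e_w)$ vanishes unless the $v_s$ are distinct neighbours of $w$. By (T), this is impossible for $r=1-c_{ij}$, so the Serre relations hold. The second claim follows from
$$\iota_F(e_i^{(r)})=\sum_{\sum r_v=r}\ \prod_{v\in F_i}e_v^{(r_v)}.\tag{3}$$
∎

Fix a dominant integral $\lambda$. Put $\tilde\lambda_{o_i}=\lambda_i$, and put $\tilde\lambda_v=0$ at all other vertices. The *ball of radius $N$* is the finite set of vertices at distance at most $N$ from a base vertex. For a ball $F$, let $V_F$ be the $\mathfrak g_F$-module $V(\tilde\lambda)$, with highest weight vector $\tilde\zeta$. Its form is positive definite by (Q2).

**Lemma 4.2.** *Let $u\in U_\nu$, and let $F$ be a ball of radius $N\ge|\nu|$. Then*
$$\langle\sigma(u)\zeta,\sigma(u)\zeta\rangle=\|\sigma(\iota_Fu)\tilde\zeta\|^2.$$

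*Proof.* Suppose that $f_{w_k}\cdots f_{w_1}\tilde\zeta\ne0$, with $k\le N$. Each $w_s$ is a base vertex or is adjacent to some $w_t$ with $t<s$. Otherwise $f_{w_s}$ would commute with the factors to its right and kill $\tilde\zeta$. Hence $w_s$ lies in the ball of radius $s-1$, and all its neighbours in $T$ belong to $F$. By (T), $\mathbf h_i$ acts on this vector by the scalar $\lambda_i-\sum_s c_{i,\tau(w_s)}$.

Since $[\mathbf e_i,\mathbf f_j]=\delta_{ij}\mathbf h_i$, it follows for $k\le N$ that
$$\mathbf e_i\,\mathbf f_{j_k}\cdots\mathbf f_{j_1}\tilde\zeta=\sum_{s:\,j_s=i}\Big(\lambda_i-\sum_{t<s}c_{ij_t}\Big)\,\mathbf f_{j_k}\cdots\widehat{\mathbf f_{j_s}}\cdots\mathbf f_{j_1}\tilde\zeta .$$
The same formula holds for $e_i,f_j,\zeta$ in $V(\lambda)$. Moreover $\mathbf e_i$ is adjoint to $\mathbf f_i$. By induction on $k\le N$, words of length $k$ have the same inner products in the two modules. ∎

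## 5. Graded modules and the Demazure recursion

A *$\Pi$-module* consists of vector spaces $X_v$, $v\in T$, of finite total dimension, and maps $x_{wv}\colon X_v\to X_w$ for all ordered pairs $v\sim w$, such that
$$\sum_{w\sim v}x_{vw}x_{wv}=0\qquad\text{for all }v.$$
These are the modules over the preprojective algebra of $T$. No signs are needed, because $T$ is bipartite.

For $k\in\mathbb Z$, let $i_k\in I$ be congruent to $k$ modulo $n$. A *grading* of $X$ is a family of decompositions $X_v=\bigoplus_kX_{k,v}$ such that $X_{k,v}=0$ unless $k\ge1$ and $i_k=\tau(v)$, and
$$x_{wv}(X_{k,v})\subseteq\bigoplus_{k-n<l<k}X_{l,w}.$$

For $k\ge1$ and $v\in T_{i_k}$, put $K_{k,v}=\mathbb C^{\tilde\lambda_v}$ if $k\le n$, and $K_{k,v}=0$ if $k>n$. A *framing* is a family of linear maps $X_{k,v}\to K_{k,v}$. A framed graded module gives complexes
$$X_{k,v}\xrightarrow{\ \phi_{k,v}\ }K_{k,v}\oplus\bigoplus_{w\sim v}\ \bigoplus_{k-n<l<k}X_{l,w}\xrightarrow{\ \psi_{k,v}\ }X_{k-n,v}.\tag{4}$$
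Here $\phi_{k,v}$ consists of the framing and the maps $x_{wv}$. The map $\psi_{k,v}$ consists of the maps $x_{vw}$ and is zero on $K_{k,v}$. The preprojective relations say exactly that $\psi_{k,v}\phi_{k,v}=0$ for all $k,v$.

Call $X$ *stable* if every $\phi_{k,v}$ is injective. Its *dimension sequence* is $\mathbf a=(a_k)_{k\ge1}$, where $a_k=\sum_v\dim X_{k,v}$. We put $a_k=0$ for $k\le0$.

Let $S=S(\lambda)$ be the **set** of dimension sequences of stable modules, and define
$$\operatorname{wt}\mathbf a=\lambda-\sum_ka_k\alpha_{i_k},\qquad S_k=\{\mathbf a\in S: a_l=0\text{ for }l>k\}.$$
Then $S_0=\{0\}$. Each $S_k$ is finite, because stability bounds $a_l$ in terms of $\lambda$ and $a_1,\dots,a_{l-1}$.

For $k\ge1$ and $i=i_k$, define
$$y_k(\mathbf a)=[k\le n]\,\lambda_i-\sum_{k-n<l<k}c_{i,i_l}\,a_l-a_k-a_{k-n},$$
where $[k\le n]$ is $1$ if $k\le n$ and $0$ otherwise. Let $\mathbf 1_k$ denote the $k$-th unit sequence.

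**Lemma 5.1.** *Let $\mathbf a\in S$ and $k\geq 1$.*

1. *If $y_k(\mathbf a)>0$, then $\mathbf a+\mathbf 1_k\in S$.*
2. *If $y_k(\mathbf a)<0$, then $k>n$ and $\mathbf a-\mathbf 1_{k-n}\in S$.*

*Proof.* Let $X$ be stable with dimension sequence $\mathbf a$, and put $i=i_k$. Sum the complexes (4) over $v\in T_i$; only finitely many are nonzero. By (T), each $X_{l,w}$ with $k-n<l<k$ and $w\in T_{i_l}$ occurs exactly $-c_{i,i_l}$ times in the middle term. Since the maps $\phi_{k,v}$ are injective,
$$y_k(\mathbf a)=\sum_{v\in T_i}\Big(\dim(\ker\psi_{k,v}/\operatorname{im}\phi_{k,v})-\dim\operatorname{coker}\psi_{k,v}\Big).$$

If this is positive, choose $v$ and $z\in\ker\psi_{k,v}\setminus\operatorname{im}\phi_{k,v}$. Adjoin a new basis vector to $X_{k,v}$, and let $\phi_{k,v}$ send it to $z$. Leave all maps unchanged on the old vectors. The relations still hold on the old vectors, and they hold on the new vector because $\psi_{k,v}(z)=0$. All the maps $\phi$ remain injective. This proves (1).

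If it is negative, some $\psi_{k,v}$ is not surjective. In particular $k>n$. Replace $X_{k-n,v}$ by a hyperplane containing $\operatorname{im}\psi_{k,v}$. This image is the sum of the images of all structure maps into $X_{k-n,v}$, so we obtain a graded submodule. It is stable for the restricted framing. This proves (2). ∎

**Proposition 5.2.** *For every $k\ge0$,*
$$\sum_{\mathbf a\in S_k}\mathrm e^{\operatorname{wt}\mathbf a}=\partial_{i_k}\cdots\partial_{i_1}\mathrm e^\lambda .$$

*Proof.* We use induction on $k$, the case $k=0$ being clear. Fix $k\ge1$ and put $i=i_k$. Put $k_s=i+(s-1)n$, and define $r$ by $k_r=k$. For $\mathbf a\in S_k$ set
$$q_0=0,\qquad q_s=y_{k_1}(\mathbf a)+\dots+y_{k_s}(\mathbf a)\quad(1\le s\le r+1).$$
The definition of $y$ gives
$$q_{r+1}=(\operatorname{wt}\mathbf a)(h_i),\qquad q_r-q_{r+1}=a_k\ge0.\tag{5}$$
For $1\le s\le r$, adding $\mathbf 1_{k_s}$ to $\mathbf a$ has the following effect. It leaves $q_t$ unchanged for $t<s$, lowers $q_s$ by $1$, and lowers $q_t$ by $2$ for $t>s$.

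Put $\varphi(\mathbf a)=\max_sq_s$ and $\kappa(\mathbf a)=\varphi(\mathbf a)-q_{r+1}$. Both are nonnegative. We define two partial operators on $S_k$.

- Suppose $\varphi(\mathbf a)>0$, and let $s$ be the first index attaining the maximum. Then $1\le s\le r$ by (5), and $y_{k_s}(\mathbf a)>0$. By Lemma 5.1, $\tilde f\mathbf a:=\mathbf a+\mathbf 1_{k_s}$ lies in $S_k$. Its maximum is $\varphi(\mathbf a)-1$, and is attained for the last time at $s$.
- Suppose $\kappa(\mathbf a)>0$, and let $s$ be the last index attaining the maximum. Then $s\le r$ and $y_{k_{s+1}}(\mathbf a)<0$. By Lemma 5.1, $s\ge1$ and $\tilde e\mathbf a:=\mathbf a-\mathbf 1_{k_s}$ lies in $S_k$. Its maximum is $\varphi(\mathbf a)+1$, and is attained for the first time at $s$.

Thus $\tilde e$ and $\tilde f$ are mutually inverse. The operator $\tilde f$ lowers $\varphi$ by $1$ and raises $\kappa$ by $1$. Hence $S_k$ is a disjoint union of strings
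$$\mathbf b,\ \tilde f\mathbf b,\ \dots,\ \tilde f^{\ell}\mathbf b,\qquad \kappa(\mathbf b)=0,\quad \ell=\varphi(\mathbf b)=(\operatorname{wt}\mathbf b)(h_i).$$
The character of such a string is $\partial_i\mathrm e^{\operatorname{wt}\mathbf b}$.

We claim that a string meets $S_{k-1}$ either in $\{\mathbf b\}$ or in the whole string. By (5) we have $a_k\le\kappa(\mathbf a)$, so $\mathbf b\in S_{k-1}$. Clearly $\tilde e$ preserves $S_{k-1}$. Now let $\mathbf a\in S_{k-1}$ satisfy $\kappa(\mathbf a)>0$. Then $q_r=q_{r+1}<\varphi(\mathbf a)$, so the maximum is not attained at $r$. Therefore $\tilde f\mathbf a$, if defined, again lies in $S_{k-1}$ and has $\kappa>0$. The claim follows.

In both cases, applying $\partial_i$ to the character of the intersection gives the character of the string, because $\partial_i^2=\partial_i$. Summing over all strings completes the induction. ∎

## 6. Monomial bases and the proof of Theorem B

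For a finitely supported sequence $\mathbf a$ of nonnegative integers, put
$$e^{(\mathbf a)}=e_{i_1}^{(a_1)}e_{i_2}^{(a_2)}\cdots\in U_{\mathbb Z}.$$
We order sequences lexicographically: $\mathbf a'>\mathbf a$ if $a'_k>a_k$ at the first index where they differ.

Let $F$ be a finite set of vertices of $T$. Following Lusztig [Lu, §12], send $e_v$ to the characteristic function of the one-dimensional $\Pi$-module at $v$. This defines a homomorphism from $U_F$ to the convolution algebra of $\Pi$-modules supported on $F$.

Indeed, the Serre relations follow from (Q1). A module with support two non-adjacent vertices is decomposable. In a module with support $v\sim w$ and dimensions $(2,1)$, the relation $x_{vw}x_{wv}=0$ forces one of the two maps to vanish, so this module is also decomposable.

Evaluation at a $\Pi$-module $X$ supported on $F$ gives a functional $\delta_X$ on $U_F$. It takes integer values on $U_{F,\mathbb Z}$.

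**Lemma 6.1.** *Let $X$ be stable with dimension sequence $\mathbf a$, and let $F$ be a ball containing its support.*

1. *We have $\delta_X(\iota_Fe^{(\mathbf a)})=1$, and $\delta_X(\iota_Fe^{(\mathbf a')})=0$ for $\mathbf a'>\mathbf a$.*
2. *If $\tilde u\in U_F$ and $\sigma(\tilde u)\tilde\zeta=0$ in $V_F$, then $\delta_X(\tilde u)=0$.*

*Proof.* (1) By (3), the function attached to $\iota_F(e_i^{(r)})$ is the characteristic function of the $r$-dimensional modules supported on $F_i$. So $\delta_X(\iota_Fe^{(\mathbf a')})$ is the Euler characteristic of the variety of chains of submodules
$$0=X^0\subseteq X^1\subseteq\cdots,$$
ending at $X$, in which $X^k/X^{k-1}$ is supported on $T_{i_k}$ and has dimension $a'_k$. These submodules need not be graded.

Let $X_{\le k}$ be the sum of the components of degree at most $k$. It is a submodule. We claim that $X_{\le k}/X_{\le k-1}$ is the largest submodule of $X/X_{\le k-1}$ supported on $T_{i_k}$.

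At $v\in T_{i_k}$, that largest submodule is the common kernel of the maps $x_{wv}$ on
$$(X/X_{\le k-1})_v=X_{k,v}\oplus X_{k+n,v}\oplus\cdots.$$
This kernel contains $X_{k,v}$. For $k'=k+n,k+2n,\dots$ there is no framing, so by stability the maps $x_{wv}$ jointly embed $X_{k',v}$ in degrees strictly between $k'-n$ and $k'$. These degree ranges are disjoint and survive in the quotient. This proves the claim.

Suppose that $a'_l=a_l$ for all $l<k$. By the claim and induction, every chain has $X^l=X_{\le l}$ for $l<k$. If also $a'_k>a_k$, there is no possible $X^k$. If $\mathbf a'=\mathbf a$, there is exactly one chain. This proves (1).

(2) By stability, the common kernel of the maps $x_{wv}$ on $X_v$ lies in degree $\tau(v)$, and the framing embeds it in $\mathbb C^{\tilde\lambda_v}$. Thus $X$ has no submodule of dimension $\tilde\lambda_v+1$ supported at $v$. So $\delta_X$ vanishes on $e_v^{\tilde\lambda_v+1}U_F$ for every $v\in F$. By the presentation (1) of §1.1, applied to $V_F$, these right ideals span the kernel of $\tilde u\mapsto\sigma(\tilde u)\tilde\zeta$. ∎

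**Proposition 6.2.** *The vectors $\sigma(e^{(\mathbf a)})\zeta$, for $\mathbf a\in S(\lambda)$, form a basis of $V(\lambda)$. The form on $V(\lambda)$ is positive definite.*

*Proof.* Let $u=\sum u_{\mathbf a}e^{(\mathbf a)}$, where $\mathbf a$ runs over elements of $S$ of a fixed weight $\lambda-\nu$, and the finitely many coefficients are not all zero. Let $\mathbf a$ be the smallest sequence with $u_{\mathbf a}\ne0$. Choose a stable $X$ with dimension sequence $\mathbf a$, and a ball $F$ of radius at least $|\nu|$ containing its support.

By Lemma 6.1(1), $\delta_X(\iota_Fu)=u_{\mathbf a}\ne0$. By Lemma 6.1(2), $\sigma(\iota_Fu)\tilde\zeta\ne0$. Lemma 4.2 now gives
$$\langle\sigma(u)\zeta,\sigma(u)\zeta\rangle>0.$$
So the stated vectors are linearly independent, and the form is positive definite on their span.

The vectors indexed by $S_k$ lie in $V_k=\mathbb C[f_{i_k}]\cdots\mathbb C[f_{i_1}]\zeta$. By equation (2) and Proposition 5.2, $\dim V_k=|S_k|$, so they span $V_k$. Every word in $I$ is a subword of $(i_1,i_2,\dots)$, so $\bigcup_kV_k=V(\lambda)$. ∎

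**Proof of Theorem B.** By §1.1, the preceding results apply to every generalized Cartan matrix. Part (1) is Proposition 6.2.

For (2), let $\mathfrak r$ be the largest ideal meeting $\mathfrak h$ trivially. It is graded by the root lattice, so $\mathfrak r=\mathfrak r^-\oplus\mathfrak r^+$, where $\mathfrak r^-=\mathfrak r\cap\mathfrak n^-$ and $\mathfrak r^+=\mathfrak r\cap\mathfrak n$ are ideals. The submodule $\mathfrak r^-V(\lambda)$ has no vector of weight $\lambda$. Since $V(\lambda)$ is irreducible, this submodule is zero.

Given $\nu$, choose $\lambda$ with $\lambda_i\ge\nu_i$ for all $i$. By the presentation of $V(\lambda)$, the map $U(\mathfrak n^-)_{-\nu}\to V(\lambda)$ is injective. Hence $\mathfrak r^-_{-\nu}=0$. Thus $\mathfrak r^-=0$, and the Chevalley involution gives $\mathfrak r^+=0$.

Part (3) follows from part (1) and (Q3). ∎

**Corollary 6.3.** *Let $u\in U_\nu$.*

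1. *If $\iota_F(u)=0$ for every finite $F$, then $u=0$.*
2. *If $\iota_F(u)\in U_{F,\mathbb Z}$ for every finite $F$, then $u\in U_{\mathbb Z}$.*

*Proof.* Choose $\lambda$ with $\lambda_i\ge\nu_i$ for all $i$. Then $U_\nu\cong V(\lambda)_{\lambda-\nu}$. By Proposition 6.2, the monomials $e^{(\mathbf a)}$ with $\mathbf a\in S(\lambda)$ of weight $\lambda-\nu$ form a basis of $U_\nu$.

For each such $\mathbf a$ choose a stable module $X_{\mathbf a}$ with this dimension sequence. Let $F$ be a ball containing all their supports. By Lemma 6.1, the matrix $\big(\delta_{X_{\mathbf a}}(\iota_Fe^{(\mathbf a')})\big)$ is unitriangular with integer entries. So the coordinates of $u$ in the monomial basis are integer linear combinations of the numbers $\delta_{X_{\mathbf a}}(\iota_Fu)$. Both claims follow. ∎

Together with Lemma 4.1, this proof shows that these monomials form a $\mathbb Z$-basis of $U_{\mathbb Z,\nu}=U_{\mathbb Z}\cap U_\nu$.

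## 7. From the forest to $H$

Let $F$ be a finite full subquiver of $T$. Write $\eta_F$ for the map $\eta$ of the ordinary path algebra $\mathbb CF$.

Given a representation $Y=(Y_v,Y_b)$ of $F$, we define a locally free $H$-module $M=\pi Y$. Put
$$M_i=\bigoplus_{v\in F_i}Y_v\otimes H_i .$$
For each arrow $b\colon w\to v$ of $F$ lying over $\beta\colon j\to i$, set
$$\beta\big(y\otimes\varepsilon_j^{p(b,w)}\big)=Y_b(y)\otimes\varepsilon_i^{d_i-1-p(b,v)}\qquad(y\in Y_w).$$
Let $\beta$ kill all other summands $Y_w\otimes\varepsilon_j^t$. This is well defined, because each port is used only once and port numbers at a vertex of type $i$ are less than $d_i$.

Since $p(b,w)<m(\beta,j)$ and $p(b,v)<m(\beta,i)$, both $\beta\varepsilon_j^{m(\beta,j)}$ and $\varepsilon_i^{m(\beta,i)}\beta$ act by zero. So the relations of $H$ hold.

**Proposition 7.1.** *For all $u\in U$,*
$$\eta(u)(\pi Y)=\eta_F(\iota_Fu)(Y).$$

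*Proof.* We may take $u=e_{j_1}\cdots e_{j_r}$. The left side is $\chi(Z)$, where $Z$ is the variety of flags $0=M^0\subset\dots\subset M^r=M$ in which $M^s$ is a locally free submodule of rank $\alpha_{j_1}+\dots+\alpha_{j_s}$. It is locally closed in a product of Grassmannians.

*Step 1: an auxiliary forest.* Let $\Gamma$ have vertices $(v,t)$, with $v\in F$ and $0\le t<d_{\tau(v)}$. It has two kinds of arrows:

- the *chain arrows* $(v,t)\to(v,t+1)$;
- for each $b\colon w\to v$ in $F$ lying over $\beta$, a *bridge* $(w,p(b,w))\to(v,d_{\tau(v)}-1-p(b,v))$ with label $\beta$.

Contracting the chains gives $F$, so $\Gamma$ is a forest. Distinct bridges with the same label have distinct sources and distinct targets, because ports are used only once. We have $M=\bigoplus_{z}M_z$ over the vertices of $\Gamma$, where $M_{(v,t)}=Y_v\otimes\varepsilon_{\tau(v)}^t$.

Let $P$ be a partition of the vertices of $\Gamma$ refining the partition $P_0$ by types. For a block $B$ of $P$, put $M_B=\bigoplus_{z\in B}M_z$. Let $Z_P\subseteq Z$ consist of the flags whose terms are graded with respect to $M=\bigoplus_BM_B$. Thus $Z_{P_0}=Z$.

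*Step 2: refining a partition.* Call two bridges *$P$-parallel* if they have the same label, their sources lie in one block, and their targets lie in one block. For an integer-valued function $g$ on the vertices of $\Gamma$, its *increment* along an arrow is its value at the target minus its value at the source. Since $\Gamma$ is a forest, increments can be prescribed arbitrarily.

Call $g$ *$P$-admissible* if it has the same increment along all chain arrows, and equal increments along any two $P$-parallel bridges. For such a $g$, let $c\in\mathbb C^*$ act on $M_z$ by $c^{g(z)}$. Each $\varepsilon_i$ is homogeneous for this action, so the action preserves the set of free $H_i$-submodules of $M_i$. Each block component $M_B\to M_{B'}$ of each $\beta$ is also homogeneous. A $P$-graded subspace is $\beta$-stable exactly when it is stable under all these components.

Hence $\mathbb C^*$ acts on $Z_P$. Its fixed locus is $Z_{P'}$, where $P'$ is the common refinement of $P$ and the level sets of $g$. By (Q1), $\chi(Z_P)=\chi(Z_{P'})$.

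*Step 3: reaching the partition into singletons.* First refine $P_0$ using a function with increment $1$ on chain arrows and $0$ on bridges. From then on, every block meets every chain at most once.

Suppose that the current partition $P$ has a block containing two vertices $z\ne z'$. They lie over distinct vertices $v,v'$ of $F$. We show that some admissible function properly refines $P$.

If some such pair lies in different connected components of $\Gamma$, use the characteristic function of one of these components. Otherwise choose the pair, among all blocks, so that the distance $\ell$ from $v$ to $v'$ is minimal. Let $v=v_0,v_1,\dots,v_\ell=v'$ be the path in $F$, and let $b_1,\dots,b_\ell$ be the corresponding bridges.

No $b_s$ with $s>1$ is $P$-parallel to $b_1$. If it were, the endpoint of $b_1$ over $v_1$ and the corresponding endpoint of $b_s$ would be distinct vertices in one block. The latter lies over $v_{s-1}$ or $v_s$, at distance less than $\ell$ from $v_1$. Distance zero is impossible because a block meets a chain at most once, and positive distance contradicts minimality.

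Now take $g$ with increment $1$ on the bridges $P$-parallel to $b_1$, and increment $0$ on all other arrows. It is admissible, and $g(z')-g(z)=\pm1$.

After finitely many refinements we reach the partition into singletons. Thus $\chi(Z)$ equals the Euler characteristic of the variety of flags in $Z$ that are graded by the vertices of $\Gamma$.

*Step 4: the graded flags.* A $\Gamma$-graded subspace stable under the loops has the form $\bigoplus_{v,t}N_{v,t}\otimes\varepsilon_{\tau(v)}^t$, with
$$N_{v,0}\subseteq N_{v,1}\subseteq\dots\subseteq N_{v,d_{\tau(v)}-1}\subseteq Y_v.$$
It is locally free exactly when $N_{v,t}=N_v$ is independent of $t$. It is then an $H$-submodule exactly when $(N_v)$ is a subrepresentation of $Y$.

So the graded flags in $Z$ are the composition series of $Y$ whose $s$-th factor is supported on $F_{j_s}$. Their Euler characteristic is $\eta_F(\mathbf e_{j_1}\cdots\mathbf e_{j_r})(Y)$. ∎

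**Proof of Theorem A.** The map $\eta$ is graded, so we may work with $u\in U_\nu$.

(1) By Section 3, only injectivity remains. If $\eta(u)=0$, Proposition 7.1 gives $\eta_F(\iota_Fu)=0$ for every finite $F$. By (Q4), $\iota_Fu=0$. Corollary 6.3(1) gives $u=0$.

(2) Convolution preserves integer-valued functions, so $\eta(U_{\mathbb Z})$ consists of integer-valued functions. Conversely, suppose that $\eta(u)$ is integer-valued. By Proposition 7.1, so is every $\eta_F(\iota_Fu)$. By (Q4), $\iota_Fu\in U_{F,\mathbb Z}$. Corollary 6.3(2) gives $u\in U_{\mathbb Z}$.

(3) The homomorphism $R\otimes U_{\mathbb Z}\to\mathcal M_R(H)$ is surjective by the definition of its target.

Let $\Lambda\subseteq\operatorname{Hom}(U_{\mathbb Z,\nu},\mathbb Z)$ be the subgroup generated by the evaluations $u\mapsto\eta(u)(M)$. Suppose that $\Lambda$ is proper. Then there are a prime $p$ and an element $u\in U_{\mathbb Z,\nu}\setminus pU_{\mathbb Z,\nu}$ on which every member of $\Lambda$ takes a value divisible by $p$. So $\eta(u/p)$ is integer-valued, contradicting (2).

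Thus every coordinate function of the lattice $U_{\mathbb Z,\nu}$ is an integer combination of evaluations. This proves injectivity over any $R$. It also shows that $\mathcal M_R(H)\otimes_R\mathcal M_R(H)$ embeds in the functions on pairs of modules. Compatibility with coproducts then follows by base change from $\mathbb Z$. ∎

In particular, the primitive elements of $\mathcal M_{\mathbb C}(H)$ form a Lie algebra isomorphic to $\mathfrak n$. Since they are supported on indecomposable modules, every positive root of $\mathfrak g$ is the rank vector of an indecomposable locally free $H$-module.
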